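\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{{\mathbb R}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Maxwell - Pauli system]{\bf Unconditional global well-posedness in the energy space for the Maxwell - Pauli system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The 3D Maxwell-Pauli system in Coulomb gauge is shown to be globally well-posed for arbitrarily large data in the energy space $H^1\times H^1\times L^2$. Uniqueness holds among all weak solutions that are bounded in this space, and $H^2$-regularity persists. A fixed nucleus of subcritical charge is allowed. The theorem includes the case without spin, where it gives uniqueness of the finite energy weak solutions of the Maxwell-Schr\"odinger system. The proof uses estimates of Zakharov type, as does Pecher's work on the Klein-Gordon-Schr\"odinger system \cite{P}, and combines them with a local smoothing estimate.
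\end{abstract}
\maketitle

\renewcommand{\thefootnote}{\fnsymbol{footnote}}
\footnotetext{\hspace{-1.8em}{\it 2020 Mathematics Subject Classification:} 35Q40, 35Q61, 35A02}

\section{Introduction and main results}

This paper treats the initial value problem for the Maxwell - Pauli system in Coulomb gauge,
\begin{align}
\label{1.1}
i\partial_t\psi&=-\nabla_A^2\psi-g\,\sigma\cdot B\,\psi+\Big(\Phi-\frac{Z}{|x|}\Big)\psi,\\
\label{1.2}
\Box A&=\cP J,\qquad \dv A=0,
\end{align}
with data
\begin{equation}
\label{1.3}
\psi(0)=\psi_0,\quad A(0)=A_0,\quad \partial_tA(0)=A_1 .
\end{equation}
The unknowns $\psi$ and $A$ are functions of $(t,x)\in\R\times\R^3$ with values in ${\mathbb C}^2$ and $\R^3$. The symbol $\sigma$ stands for the three Pauli matrices, $\cP$ is the projection onto divergence free fields, $\Box=\partial_t^2-\Delta$, and
\begin{gather*}
\nabla_A=\nabla-iA,\qquad B=\curl A,\qquad \Phi=\frac1{4\pi|x|}*|\psi|^2,\\
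J=2\im\langle\psi,\nabla_A\psi\rangle+g\curl\langle\psi,\sigma\psi\rangle .
\end{gather*}
For $g=1$ the equations govern a nonrelativistic electron with spin, moving in its own electromagnetic field and in the field of a nucleus of charge $Z$. For $g=Z=0$ they reduce to the Maxwell - Schr\"odinger system.

Formally the charge $\|\psi\|_{L^2}^2$ and the energy
\begin{align*}
E_Z&=(1-g)\|\nabla_A\psi\|_{L^2}^2+g\|\sigma\cdot\nabla_A\psi\|_{L^2}^2-Z\int\frac{|\psi|^2}{|x|}\,dx\\
&\quad+\frac12\big(\|\nabla\Phi\|_{L^2}^2+\|\nabla A\|_{L^2}^2+\|\partial_tA\|_{L^2}^2\big)
\end{align*}
are constant. The natural space for $(\psi,A,\partial_tA)$ is therefore
$$\cH=\{(\psi_0,A_0,A_1)\in H^1\times H^1\times L^2:\ \dv A_0=\dv A_1=0\}.$$

For the Maxwell - Schr\"odinger system, local smooth solutions go back to Nakamitsu and Tsutsumi \cite{NT}. Guo, Nakamitsu and Strauss \cite{GNS} constructed global weak solutions of finite energy, without uniqueness. Nakamura and Wada \cite{NW} obtained unique global solutions above the energy regularity. Bejenaru and Tataru \cite{BT} proved global well-posedness in $\cH$, the rough solutions being characterized as limits of regular ones. For the planar problem see Wada \cite{W}.

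Much less is known in the presence of spin. Kieffer \cite{K} constructed global weak solutions of finite energy for $g=1$, also for several electrons, provided the charges are small enough for the energy to be bounded below. To our knowledge it has remained open whether these solutions are unique, whether they conserve the energy, and whether regular data of arbitrary size lead to global strong solutions. We answer all three questions affirmatively for one electron (Theorems \ref{T1}, \ref{T2} and \ref{T3}). For $g=Z=0$, existence and continuous dependence are due to \cite{BT}, and the new statement is uniqueness in the whole class of weak solutions of \cite{GNS}.

Our argument has parallels with Pecher's treatment \cite{P} of the Klein - Gordon - Schr\"odinger system. Following an idea of Zhou \cite{Z}, he uses the equations themselves to place an arbitrary solution in Bourgain spaces of lower spatial regularity. He then recovers the lost derivatives from the bilinear estimates for the Zakharov system \cite{BHHT}, \cite{BH}, which gain half a derivative for comparable frequencies and exploit a large modulation otherwise. This fits our problem, since the spin coupling is of Zakharov type: $B$ is a potential in \eqref{1.1}, and $\Box B$ contains two derivatives of $\langle\psi,\sigma\psi\rangle$. For unconditional uniqueness for the Zakharov system itself see \cite{MN}.

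Because of the term $A\cdot\nabla\psi$, the equation only confines the modulation at frequency $N$ to size about $N$. The gain of half a derivative then leaves the estimates for the difference of two solutions exactly at the borderline. To get past it we use that $\psi$ travels at speed $N$, whereas $A$ travels at speed one. Local smoothing, which is also an ingredient of \cite{BT} and \cite{W}, is thus built into the bilinear estimate (Proposition \ref{P1}). That estimate in turn controls the errors in a commutator proof of local smoothing (Proposition \ref{P4}). No parametrix is needed. In contrast to \cite{P}, our global argument uses the energy.

We now introduce the norms. Let $P_N$, $N=1,2,4,\dots$, be the usual smooth dyadic projections in $x$, and write $u_N=P_Nu$. A function \emph{has frequency $N$} if its spatial Fourier transform is supported in $N/2\le|\xi|\le2N$, or in $|\xi|\le2$ when $N=1$. Let $Q_j=j+[0,1]^3$ for $j\in{\mathbb Z}^3$, and put $\cL=i\partial_t+\Delta$. All space-time norms refer to an interval $I=[0,T]$ with $T\le1$. For the Schr\"odinger part we set
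\begin{align*}
\|u\|_{X_N}&=\|u\|_{L^\infty L^2}+N^{-1}\|\cL u\|_{L^2L^2},\\
\|u\|_{Y_N}&=\|u\|_{L^\infty L^2}+N^{\frac12}\sup_j\|u\|_{L^2(I\times Q_j)},
\end{align*}
and $\|u\|_{S_N}=\|u\|_{X_N}+\|u\|_{Y_N}$. The first is a dyadic piece of the norm of $L^\infty L^2\cap X^{-1,1}$, in Bourgain's notation. For the wave part we set
\begin{align*}
\|a\|_{V_K}&=\|a\|_{L^\infty L^2}+K^{-1}\|\partial_ta\|_{L^\infty L^2},\\
\|a\|_{W_K}&=\|a\|_W+K^{-1}\|\partial_ta\|_W,\qquad \|a\|_W^2=\sum_j\|a\|^2_{L^\infty(I,L^2(Q_j))}.
\end{align*}
Spatial translations change these norms at most by a fixed factor. Hence convolution with an $L^1$-kernel is bounded in each of them.

By a \emph{finite energy solution} on a compact interval we mean a distributional solution of \eqref{1.1}, \eqref{1.2} for which $(\psi,A,\partial_tA)$ is essentially bounded in $\cH$. Then $\partial_t\psi$ and $\partial_t^2A$ are bounded in $H^{-1}$. Consequently the solution is weakly continuous in $\cH$, so that \eqref{1.3} makes sense, and its charge is constant.

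It is convenient to write \eqref{1.1} in the form
\begin{equation}
\label{1.4}
\cL\psi=G:=2iA\cdot\nabla\psi+U\psi+R\psi,
\end{equation}
where
$$U=-g\,\sigma\cdot B-(1-P_1)\frac Z{|x|}\in L^\infty L^2,\qquad R=|A|^2+\Phi-P_1\frac Z{|x|}.$$
By Hardy's inequality $R-|A|^2\in L^\infty W^{1,\infty}$. For a real divergence free field $h$ we introduce the symmetric operator
$$\Gamma(h)=2ih\cdot\nabla-g\,\sigma\cdot\curl h .$$
The quadratic part $J_2=J+2A|\psi|^2$ of the current then satisfies
\begin{equation}
\label{1.5}
\int h\cdot J_2\,dx=-\langle\psi,\Gamma(h)\psi\rangle_{L^2}.
\end{equation}

The first result is local in time and needs no condition on $g$ or $Z$.

\begin{theorem}
\label{T1}
Let $g,Z\in\R$. Let $(\psi,A)$ and $(\tilde\psi,\tilde A)$ be finite energy solutions on $[0,T_0]$ whose norms in $\cH$ are at most ${\mathcal E}$. Then
$$d(t)=\|(\psi-\tilde\psi)(t)\|_{L^2}+\|(A-\tilde A)(t)\|_{H^{\frac34}}+\|\partial_t(A-\tilde A)(t)\|_{H^{-\frac14}}$$
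satisfies $d(t)\le C({\mathcal E},T_0,g,Z)\,d(0)$ on $[0,T_0]$. In particular, a finite energy solution is determined by its data.
\end{theorem}

For $0\le g\le1$ and $q>0$, let $Z_c(g,q)$ be the supremum of all $Z\ge0$ such that $E_Z$ is bounded below on $\cH_q=\cH\cap\{\|\psi_0\|_{L^2}^2\le q\}$. We shall see that $Z_c(g,q)=\infty$ for $g<1$, and that $Z_c(1,q)>0$. The occurrence of a critical charge for $g=1$ was discovered in \cite{FLL}, \cite{LY}. The value $Z=0$ is always admissible in the following theorem.

\begin{theorem}
\label{T2}
Let $0\le g\le1$, $q>0$ and $0\le Z<Z_c(g,q)$. For all data in $\cH_q$ the problem \eqref{1.1}, \eqref{1.2}, \eqref{1.3} has a solution with
$$(\psi,A,\partial_tA)\in C^0(\R,\cH).$$
It coincides with every finite energy solution that has the same data, and it conserves charge and energy. For every $T_0>0$ the solution map is continuous from $\cH_q$ to $C^0([-T_0,T_0],\cH)$.
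\end{theorem}

Regular data lead to global strong solutions.

\begin{theorem}
\label{T3}
If, in the situation of Theorem \ref{T2}, the data also belong to $H^2\times H^2\times H^1$, then
$$(\psi,A,\partial_tA)\in L^\infty_{loc}(\R,H^2\times H^2\times H^1),\qquad \partial_t\psi\in L^\infty_{loc}(\R,L^2).$$
\end{theorem}

\noindent{\bf Remark:} We make no claim about global existence for $g=1$ and $Z\ge Z_c$, or about the system with several electrons.

\medskip

The following linear estimates will be used.

\begin{prop}
\label{Str}
We have
\begin{equation}
\label{1.6}
\|e^{it\Delta}f\|_{L^2L^6}\lesssim\|f\|_{L^2}.
\end{equation}
If $\widehat f$ is supported in $N/4\le|\xi|\le4N$, or if $N=1$ and $\widehat f$ is supported in $|\xi|\le4$, then
\begin{equation}
\label{1.7}
\|e^{it\Delta}f\|_{L^4_xL^2_t}\lesssim N^{-\frac14}\|f\|_{L^2}.
\end{equation}
If $a$ has frequency $K$ and $2\le r<\infty$, then
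\begin{equation}
\label{1.8}
\|a\|_{L^2L^r}\lesssim K^{1-\frac2r}\big(\|a\|_{V_K}+K^{-1}\|\Box a\|_{L^1L^2}\big).
\end{equation}
\end{prop}

Here \eqref{1.6} is the endpoint Strichartz estimate. Estimate \eqref{1.8} follows from the wave Strichartz estimate in $L^pL^r$ with $\frac1p+\frac1r=\frac12$ and H\"older's inequality in $t$. Both can be found in \cite{KT}.

Estimates like \eqref{1.7} are known consequences of restriction theorems, cf. \cite{RV}. Indeed, Plancherel's theorem in $t$ gives
$$\int_\R|e^{it\Delta}f(x)|^2dt=c\int_0^\infty\Big|\int_{S^2}e^{i\rho x\cdot\omega}\widehat f(\rho\omega)\,d\omega\Big|^2\rho^3d\rho .$$
By the Stein - Tomas inequality $\|\widehat{F\,d\omega}\|_{L^4(\R^3)}\lesssim\|F\|_{L^2(S^2)}$ (see \cite{S}), the $L^2_x$-norm of the right hand side is $\lesssim\int|\xi|^{-1/2}|\widehat f|^2d\xi$. For $N=1$ Bernstein's inequality suffices.

The next lemma is the subdivision argument of \cite{BGT} and \cite{KTz}, which was applied to the Maxwell - Schr\"odinger system in \cite{NW}.

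\begin{lemma}
\label{L1}
Let $\tau>0$. Divide an interval $I'=[t_0,t_1]\subset I$ into the least possible number of equal intervals $I_k$ of length at most $\tau$. Then
$$\sum_k\|w\|^2_{L^2(I_k,L^6)}\lesssim\|w(t_0)\|_{L^2}^2+\tau^{-1}\|w\|^2_{L^2(I',L^2)}+\tau\|\cL w\|^2_{L^2(I',L^2)}.$$
If $w$ has Fourier support as in \eqref{1.7}, the same bound holds for $N^{\frac12}\sum_k\|w\|^2_{L^4_xL^2_t(I_k)}$.
\end{lemma}

\begin{proof}
By Duhamel's formula and \eqref{1.6} or \eqref{1.7}, the $k$-th term is bounded by a constant times
$$\min_{t\in I_k}\|w(t)\|_{L^2}^2+\tau\|\cL w\|^2_{L^2(I_k,L^2)}.$$
If there is only one interval, take $t=t_0$. Otherwise $|I_k|\ge\tau/2$, and the minimum is bounded by the mean value.
\end{proof}

Taking $\tau=1/N$ and using Bernstein's inequality, we obtain for $u$ of frequency $N$
\begin{equation}
\label{1.9}
N^{-\frac12}\|u\|_{L^2L^6}+N^{-1}\|u\|_{L^2L^\infty}\lesssim\|u\|_{X_N}.
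\end{equation}

\begin{lemma}
\label{L2}
{\bf a.} If $a$ has frequency $K$, then $\|a\|_{W_K}\lesssim\|a\|_{V_K}+K^{-1}\|\Box a\|_{L^1L^2}$.\\
{\bf b.} Let $\Box a=\cP F$ with zero data. Assume that
$$\Big|\int_0^t\!\!\int h\cdot F\,dx\,dt'\Big|\le c_K\|h\|_{V_K}$$
for all $t\in I$ and all real divergence free solutions $h$ of $\Box h=0$ that have frequency $K$. Then $K\|a_K\|_{V_K}\lesssim c_K$.
\end{lemma}

\begin{proof}
The local energy inequality and finite speed of propagation give
$$\|\nabla_{t,x}a\|_W\lesssim\|\nabla_{t,x}a(0)\|_{L^2}+\|\Box a\|_{L^1L^2}.$$
For $K\ge2$ we recover $Ka$ from $\nabla a$ by convolution with a kernel that is bounded in $L^1$. For $K=1$ we integrate $\partial_ta$ in time. This proves a.

For b, the integral equals $\int(\partial_ta\cdot h-a\cdot\partial_th)(t)\,dx$. Choose $h(t)=P_K^2\partial_ta(t)$ and $\partial_th(t)=-K^2P_K^2a(t)$.
\end{proof}

Some conventions remain to be fixed. Inner products are antilinear in the first argument, and $\iint$ denotes integration over $I\times\R^3$. Implicit constants never depend on $T\le1$ or on dyadic parameters. They may depend on $g$, $Z$ and on a bound for the solutions in $\cH$. An estimate containing $N^{\alpha+}$ holds with $N^{\alpha+\epsilon}$ for every $\epsilon>0$, with a constant depending on $\epsilon$. The letter $\delta$ denotes positive numbers that may change from line to line. Finally, $u_{\sim N}=\sum_{N/4\le M\le4N}u_M$.

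\section{Local estimates and unconditional uniqueness}

We begin with the two estimates of Zakharov type. The first concerns Schr\"odinger waves of comparable frequency.

\begin{prop}
\label{P1}
Let $u$ have frequency $N$, and let $K\lesssim N$. Then
\begin{align}
\label{2.1}
\iint|a|\,|u|^2&\lesssim\|a\|_{W_K}\|u\|_{X_N}\|u\|_{Y_N},\\
\label{2.2}
\iint|a|\,|u|^2&\lesssim K^{\frac12}\|a\|_{V_K}\|u\|_{X_N}\|u\|_{Y_N}.
\end{align}
If $a$ has frequency $K$, then also
\begin{equation}
\label{2.3}
\|au\|_{L^2L^2}\lesssim K^2N^{-\frac12}\|a\|_{V_K}\|u\|_{Y_N}.
\end{equation}
\end{prop}

\begin{proof}
Fix a Schwartz function $\theta$ with $\theta\ge1$ on $Q_0$ and with $\widehat\theta$ supported in $|\xi|\le\frac12$. Put $w_j=\theta(\cdot-j)u$. Let $I'=[t_0,t_1]\subset I$, and write $\|\cdot\|$ for the norm of $L^2(I'\times\R^3)$. Define
$$\alpha_j=\sup\big\{\|a\|_{L^2_x(Q_j)L^\infty_t(I'')}:\ I''\subset I',\ |I''|\le1/N\big\},\qquad \beta_j=N\|w_j\|+\|\cL w_j\|.$$
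For $w_j\neq0$ we use Lemma \ref{L1} with $\tau=\|w_j\|/\beta_j\le1/N$. Together with H\"older's inequality this gives
$$\int_{I'}\int_{Q_j}|a|\,|u|^2\le\alpha_j\sum_k\|w_j\|^2_{L^4_xL^2_t(I_k)}\lesssim N^{-\frac12}\alpha_j\big(\|w_j(t_0)\|_{L^2}^2+\|w_j\|\beta_j\big).$$
We have $\|w_j\|\lesssim N^{-1/2}\|u\|_{Y_N}$. Since $[\Delta,\theta]$ has order one, we also have $\|\beta\|_{\ell^2}\lesssim N\|u\|+\|\cL u\|$. Summing over $j$, we find
\begin{equation}
\label{2.4}
\int_{I'}\int|a|\,|u|^2\lesssim\|\alpha\|_{\ell^2}\Big(N^{-\frac12}\|u\|^2_{L^\infty L^2}+\|u\|_{Y_N}\big(\|u\|+N^{-1}\|\cL u\|\big)\Big).
\end{equation}

The fundamental theorem of calculus in $t$ shows that $\|\alpha\|_{\ell^2}\lesssim\|a\|_{W_K}$. So the choice $I'=I$ gives \eqref{2.1}.

If $|I'|\le1/K$, we have instead $\|\alpha\|_{\ell^2}\le\|a\|_{L^2_xL^\infty_t(I')}\le\|a\|_{V_K}$. Divide $I$ into $K$ such intervals and add the bounds \eqref{2.4}. The Cauchy - Schwarz inequality and $KN^{-1/2}\lesssim K^{1/2}$ give \eqref{2.2}.

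Finally, if $a$ has frequency $K$, then $|a|$ is dominated by the convolution of $\sup_t|a|$ with $CK^3(1+K|x|)^{-10}$. Moreover $\sup_t|a|^2\le|a(0)|^2+2\int_I|a||\partial_ta|\,dt$. Therefore
$$\sum_j\|a\|^2_{L^\infty(I\times Q_j)}\lesssim K^3\|a\|^2_{L^2_xL^\infty_t}\lesssim K^4\|a\|_{V_K}^2,$$
and \eqref{2.3} follows.
\end{proof}

For separated frequencies one of the modulations has size $N^2$, as in \cite[Prop. 2.2]{P}. We exploit this by an integration by parts in time, a device used for the Zakharov system in \cite{OT}.

\begin{prop}
\label{P2}
Let $u$ and $v$ have frequencies $N$ and $M\le N/8$, respectively. Then
$$\Big|\iint a\,\bar u\,v\Big|\lesssim\frac MN\,\|a\|_{V_N}\|u\|_{X_N}\|v\|_{X_M}.$$
\end{prop}

\begin{proof}
Normalize the three norms to be one, and put $w=\Delta^{-1}u$. Then $\|w\|_{X_N}\le4N^{-2}$. From $u=\cL w-i\partial_tw$ and $i\partial_tv=\cL v-\Delta v$ we get
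\begin{align*}
\iint a\bar uv&=\iint a\,\overline{\cL w}\,v-i\iint\partial_ta\,\bar wv-\iint a\bar w\,\cL v\\
&\quad+i\Big[\int a\bar wv\,dx\Big]_0^T+\iint a\bar w\,\Delta v .
\end{align*}
By \eqref{1.9} the first two terms are $\lesssim N^{-1}\|v\|_{L^2L^\infty}\lesssim M/N$. The third is
$$\lesssim\|w\|_{L^2L^6}\|\cL v\|_{L^2L^3}\lesssim N^{-\frac32}M^{\frac32}.$$
The boundary term is $\lesssim N^{-2}M^{3/2}$.

The last term has the same form as the left hand side, and
$$\|w\|_{X_N}\|\Delta v\|_{X_M}\le16M^2N^{-2}\le\tfrac14 .$$
Repeating the argument therefore leads to a convergent geometric series.
\end{proof}

From now on $(\psi,A)$ is an arbitrary finite energy solution on $I$. The equations alone place it in the spaces defined above.

\begin{prop}
\label{P3}
For each $r\in[6,\infty)$ there is $\delta>0$ with
\begin{equation}
\label{2.5}
\|\psi\|_{L^2L^r}+\|A\|_{L^2L^r}\lesssim T^\delta .
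\end{equation}
Moreover
\begin{gather}
\label{2.6}
\|\psi_N\|_{X_N}\lesssim N^{-1+},\\
\label{2.7}
K\|P_KA\|_{W_K}+\|U_K\|_{W_K}+K^{-1}\|U_K\|_{L^2L^\infty}\lesssim K^{0+}.
\end{gather}
\end{prop}

\begin{proof}
Suppose that the left hand side of \eqref{2.5} is $\lesssim1$ for some $r\ge6$. This is true for $r=6$. Then $A\cdot\nabla\psi$ and $\sigma\cdot B\psi$ are bounded in $L^2L^p\subset L^2H^{-3/r}$, where $\frac1p=\frac12+\frac1r$. The remaining terms of $G$ are bounded in $L^\infty L^2$ by the inequalities of Sobolev and Hardy. Lemma \ref{L1} with $\tau=N^{-1-3/r}$ gives
$$\|\psi_N\|_{L^2L^6}\lesssim N^{-\frac12+\frac3{2r}}.$$
By Bernstein's inequality $\psi$ is bounded in $L^2L^{r_1}$ for $6\le r_1<2r$, and in particular for $r_1=\frac95r$.

It follows that $J$ is bounded in $L^2H^{-5/(3r)}$. Now \eqref{1.8} gives
$$\|P_KA\|_{L^2L^{r_2}}\lesssim K^{-\frac2{r_2}+\frac5{3r}},$$
which is summable for $r_2=\frac{11}{10}r$. So our assumption holds with $\frac{11}{10}r$ in place of $r$, and by iteration it holds for all finite $r\ge6$. Interpolation with $L^\infty L^6$ and H\"older's inequality in $t$ supply the factor $T^\delta$.

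We have also shown that $G$ and $J$ are bounded in $L^2H^{-\epsilon}$ for every $\epsilon>0$. This gives \eqref{2.6} and, by Lemma \ref{L2}a, the first two bounds in \eqref{2.7}. The last bound follows from \eqref{2.5}, Bernstein's inequality and $\|P_K|x|^{-1}\|_{L^\infty}\lesssim K$.
\end{proof}

For local smoothing we use the classical positive commutator method, with the self-adjoint operators
$$\cM=\frac1{iN}P_N(m\,\partial_l+\partial_l\,m)P_N,\qquad m(x)=\arctan(x_l-y),$$
where $l\in\{1,2,3\}$ and $y\in\R$. Put $\omega_N(x)=N^3(1+N|x|)^{-10}$. The kernel $k$ of $\cM$ satisfies, uniformly in $l$ and $y$,
\begin{equation}
\label{2.8}
|k(x,x')|+N^{-1}|\nabla_xk(x,x')|+|(\nabla_x+\nabla_{x'})k(x,x')|\lesssim\omega_N(x-x').
\end{equation}
For the last term, note that $\nabla_x+\nabla_{x'}$ only differentiates $m$.

The function $\cM u$ has frequency $N$. Furthermore $|\cM u|\lesssim\omega_N*|u_N|$ and $\|[\Delta,\cM]u\|_{L^2}\lesssim N\|u_N\|_{L^2}$. Hence
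\begin{equation}
\label{2.9}
\|\cM u\|_{X_N}\lesssim\|u_N\|_{X_N},\qquad\|\cM u\|_{Y_N}\lesssim\|u_N\|_{Y_N}.
\end{equation}

\begin{prop}
\label{P4}
Let $s\in\{0,1\}$ and $0\le c\le b\le\frac12$. Let $u\in L^\infty H^1$ solve
$$\cL u=2iA\cdot\nabla u+Uu+f$$
with $f\in L^\infty H^{-1}$. Suppose that for all $N$
$$\|u_N\|_{X_N}\le N^{-s+c}\Lambda,\qquad\|u_N\|_{Y_N}\le N^{-s+b}\Lambda .$$
Then
$$\|u_N\|_{Y_N}^2\lesssim N^{-2s+b+c+}\Lambda^2+\sup_{l,y}\Big|\iint\langle\cM u,f\rangle\Big| .$$
\end{prop}

\begin{proof}
We may assume $N\ge64$. Put $v=\cM u$. A direct computation gives
$$\frac d{dt}\langle u,\cM u\rangle_{L^2}=\frac1N\int\big(4m'|\partial_lu_N|^2-m'''|u_N|^2\big)dx+2\im\langle v,\cL u\rangle_{L^2}.$$
Integrate in $t$ and use all $l$ and $y$. Since $Nu_N$ is a convolution of $\nabla u_N$ with a kernel that is bounded in $L^1$, we obtain
$$\|u_N\|_{Y_N}^2\lesssim\|u_N\|^2_{L^\infty L^2}+\sup_{l,y}\Big|\im\iint\langle v,\cL u\rangle\Big| .$$
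It remains to estimate the contributions of $2iA\cdot\nabla u$ and $Uu$. We decompose the coefficients into pieces of frequency $K$, and $u$ into pieces $u_M$.

\noindent{\bf Case 1:} The terms with $a=P_KA$ and $K\le N/64$.\\
Only $w=u_{\sim N}$ contributes. As $a\cdot\nabla$ is skew-adjoint,
$$\im\langle\cM w,2ia\cdot\nabla w\rangle_{L^2}=-\langle w,[a\cdot\nabla,\cM]w\rangle_{L^2}.$$
The commutator has the kernel
$$(a(x)-a(x'))\cdot\nabla_xk+a(x')\cdot(\nabla_x+\nabla_{x'})k .$$
Write $a(x)-a(x')$ as an integral of $\nabla a$. Then use \eqref{2.8} and $2|w(x)||w(x')|\le|w(x)|^2+|w(x')|^2$. By \eqref{2.1} and \eqref{2.7}, the contribution is at most a constant times
$$\sup_{z\in\R^3}\iint(|\nabla a|+|a|)(t,x+z)\,|w(t,x)|^2\lesssim K^{0+}N^{-2s+b+c}\Lambda^2 .$$

In all remaining terms the coefficient is either $U_K$, or $P_KA$ with $K>N/64$. In the second case the term vanishes unless $M\lesssim K$, so the derivative on $u_M$ costs at most a factor $K$. By \eqref{2.7} we are thus left with integrals $\iint a\,\bar v\,w$, where $\|a\|_{W_K}\lesssim K^{0+}$, and where $w$ has frequency $M$ and obeys the same bounds as $u_M$.

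\noindent{\bf Case 2:} $N/8<M<8N$, hence $K\lesssim N$.\\
The Cauchy - Schwarz inequality, \eqref{2.1} and \eqref{2.9} give the bound $K^{0+}N^{-2s+b+c}\Lambda^2$.

\noindent{\bf Case 3:} $M\le N/8$, hence $K\sim N$.\\
Proposition \ref{P2} gives $N^{0+}\frac MNM^{-s+c}N^{-s+c}\Lambda^2$. As $s\le1$, the sum over $M$ is $\lesssim N^{-2s+2c+}\Lambda^2$.

\noindent{\bf Case 4:} $M\ge8N$, hence $K\sim M$.\\
Proposition \ref{P2} gives $M^{0+}\frac NMM^{-s+c}N^{-s+c}\Lambda^2$. The sum over $M$ is again $\lesssim N^{-2s+2c+}\Lambda^2$.

In Cases 1 and 2 the summation over $K\lesssim N$ costs a factor $N^{0+}$. Since $c\le b$, the proof is complete.
\end{proof}

We can now estimate the form that couples the two equations,
$$\cT_\psi(h,v)=\iint\langle v,\Gamma(h)\psi\rangle .$$

\begin{prop}
\label{P5}
Every finite energy solution satisfies
\begin{equation}
\label{2.10}
\|\psi_N\|_{S_N}\lesssim N^{-1+}.
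\end{equation}
Let $h$ and $v$ have frequencies $K$ and $N$, and put $N_*=\max(K,N)$. Then
\begin{align}
\label{2.11}
|\cT_\psi(h,v)|&\lesssim K^{\frac{13}{20}}\,\frac N{N_*}\,N_*^{-\frac1{20}+}\|h\|_{V_K}\|v\|_{S_N},\\
\label{2.12}
|\cT_\psi(h,v)|&\lesssim K^{\frac15}\,\frac N{N_*}\,N_*^{-\frac1{20}+}\|h\|_{W_K}\|v\|_{S_N},\\
\label{2.13}
|\cT_\psi(h,v)|&\lesssim TK^{\frac32}\|h\|_{L^\infty L^2}\|v\|_{L^\infty L^2}.
\end{align}
\end{prop}

\begin{proof}
We apply Proposition \ref{P4} to $u=\psi$, with $s=1$ and $f=R\psi$. By \eqref{2.5}, $\nabla(|A|^2\psi)$ is bounded in $L^1L^p$ for all $p<2$ close to $2$. Also $(R-|A|^2)\psi$ is bounded in $L^\infty H^1$. Therefore
$$\Big|\iint\langle\cM\psi,f\rangle\Big|\lesssim N^{-2+}.$$
By \eqref{2.6} any small $c>0$ is admissible, and $b=\frac12$ is admissible for trivial reasons. The proposition allows us to replace an admissible $b$ by any number larger than $b/2$. Iteration gives \eqref{2.10}.

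Estimate \eqref{2.13} follows from the inequalities of H\"older and Bernstein. For the other two we decompose $\psi=\sum_M\psi_M$. The derivative in $\Gamma(h)$ costs a factor $K+M$.

\noindent{\bf Case 1:} $N/8<M<8N$, hence $K\lesssim N\sim N_*$.\\
Here $(K+M)\|\psi_M\|_{S_M}\lesssim N^{0+}$. By the Cauchy - Schwarz inequality and Proposition \ref{P1}, the contribution is bounded by $N^{0+}\|v\|_{S_N}$ times either of
$$\min\big(K^{\frac12},K^2N^{-\frac12}\big)\|h\|_{V_K},\qquad\min\big(1,K^2N^{-\frac12}\big)\|h\|_{W_K}.$$
Estimate each minimum by the geometric mean with weights $\frac9{10}$ and $\frac1{10}$.

\noindent{\bf Case 2:} $M\le N/8$, hence $K\sim N$.\\
Proposition \ref{P2} gives $N\cdot\frac MN\cdot M^{-1+}\|h\|_{V_K}\|v\|_{X_N}$. The sum over $M$ is $\lesssim K^{0+}\|h\|_{V_K}\|v\|_{X_N}$.

\noindent{\bf Case 3:} $M\ge8N$, hence $K\sim M\sim N_*$.\\
Proposition \ref{P2} gives $\frac NKK^{0+}\|h\|_{V_K}\|v\|_{X_N}$.

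As $\|h\|_{V_K}\le\|h\|_{W_K}$, the bounds in Cases 2 and 3 imply both \eqref{2.11} and \eqref{2.12}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Put $u=\psi-\tilde\psi$, $a=A-\tilde A$ and $D=\sup_{t\in I}d(t)$. Then $\|a_K\|_{V_K}\lesssim K^{-3/4}D$ and $\|a\|_{L^\infty L^3}\lesssim D$. By \eqref{1.4},
$$\cL u=2iA\cdot\nabla u+Uu+Ru+f_1+f_2,$$
where
$$f_1=\Gamma(a)\tilde\psi,\qquad f_2=\big(a\cdot(A+\tilde A)+\Phi-\tilde\Phi\big)\tilde\psi .$$
Hardy's inequality gives $\|\Phi-\tilde\Phi\|_{L^\infty}\lesssim\|u\|_{L^2}$. In $f_1$ we write $(\partial a)\tilde\psi=\partial(a\tilde\psi)-a\,\partial\tilde\psi$. Using $L^{6/5}\subset H^{-1}$ and \eqref{2.5}, we obtain
\begin{gather}
\label{2.14}
\|Ru\|_{L^\infty H^{-1}}+\|f_1\|_{L^\infty H^{-1}}+\|f_2\|_{L^\infty H^{-1}}\lesssim D,\\
\label{2.15}
\|P_N(Ru)\|_{L^1L^2}\lesssim N^{0+}D,\qquad\|f_2\|_{L^1L^2}\lesssim T^\delta D .
\end{gather}
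For the last bound, $a$ is placed in $L^\infty L^3$ and the other two factors in $L^2L^{12}$.

Define
$$\Lambda=D+\sup_NN^{-\frac1{40}}\|u_N\|_{Y_N}.$$
This number is finite, because $u\in L^\infty H^1$.

\noindent{\bf a.} We show that $\|u_N\|_{X_N}\lesssim N^{\frac1{50}}\Lambda$.\\
Since $A\cdot\nabla u=\dv(Au)$, estimate \eqref{2.5} gives $\|P_N(A\cdot\nabla u)\|_{L^2L^2}\lesssim N^{1+}D$. By \eqref{2.7},
$$\|P_N(U_Ku)\|_{L^2L^2}\lesssim K^{1+}D\quad\text{for all }K.$$
If $K\ge16N$, only $u_{\sim K}$ contributes to this term. We then use the local Bernstein inequality $\|P_NF\|_{L^2}^2\lesssim N^3\sum_j\|F\|^2_{L^1(Q_j)}$ and get the second bound
$$\|P_N(U_Ku)\|_{L^2L^2}\lesssim N^{\frac32}\|U_K\|_W\sup_j\|u_{\sim K}\|_{L^2(I\times Q_j)}\lesssim N^{\frac32}K^{-\frac{19}{40}+}\Lambda .$$
Take the first bound for $K\le16N^{60/59}$ and the second otherwise. This gives
$$\|P_N(Uu)\|_{L^2L^2}\lesssim N^{\frac{60}{59}+}\Lambda .$$
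Together with \eqref{2.14} this proves the claim.

\noindent{\bf b.} We show that
\begin{equation}
\label{2.16}
\|u_N\|_{S_N}\lesssim N^{\frac1{40}}D .
\end{equation}
Apply Proposition \ref{P4} with $s=0$, $b=\frac1{40}$, $c=\frac1{50}$ and $f=Ru+f_1+f_2$. By \eqref{2.15}, the terms $Ru$ and $f_2$ contribute $\lesssim N^{0+}D^2$. By \eqref{2.9}, \eqref{2.11} and part a,
$$\Big|\iint\langle\cM u,f_1\rangle\Big|\le\sum_K|\cT_{\tilde\psi}(a_K,\cM u)|\lesssim\sum_KK^{-\frac1{10}}N^{-\frac1{20}+}N^{\frac1{40}}D\Lambda\lesssim\Lambda^2 .$$
Thus $\|u_N\|_{Y_N}\lesssim N^{\frac9{400}+}\Lambda$.

Since $\frac9{400}<\frac1{40}$, there is $N_0$, independent of $T$, such that $N^{-1/40}\|u_N\|_{Y_N}\le\frac12\Lambda$ for $N\ge N_0$. For $N<N_0$ we have $\|u_N\|_{Y_N}\lesssim N_0^{1/2}D$. Hence $\Lambda\lesssim D$, and \eqref{2.16} follows.

\noindent{\bf c.} The Schr\"odinger part.\\
We have $u\in L^\infty H^1$ and $\partial_tu\in L^\infty H^{-1}$, and the operator $2iA\cdot\nabla+U+R$ is symmetric. Therefore
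$$\|u(t)\|_{L^2}^2=\|u(0)\|_{L^2}^2+2\im\int_0^t\!\!\int\langle u,f_1+f_2\rangle .$$
All our estimates remain valid with $[0,t]$ in place of $I$. By \eqref{2.11}, \eqref{2.13} and \eqref{2.16},
$$|\cT_{\tilde\psi}(a_K,u_N)|\lesssim\min\big(K^{-\frac1{10}}N_*^{-\frac1{50}},\,TK^{\frac34}\big)D^2 .$$
The geometric mean with weights $\frac{99}{100}$ and $\frac1{100}$ is summable over $K$ and $N$. Using also \eqref{2.15}, we arrive at
$$\|u\|_{L^\infty L^2}\lesssim d(0)+T^\delta D .$$

\noindent{\bf d.} The wave part.\\
We have $\Box a=\cP(J-\tilde J)$. The difference of the cubic terms is bounded pointwise by a constant times
$$|a||\psi|^2+|\tilde A|(|\psi|+|\tilde\psi|)|u| .$$
By \eqref{2.5} with $r=12$ and $r=24$, its norm in $L^1L^2+L^1L^{12/7}\subset L^1H^{-1/4}$ is $\lesssim T^\delta D$.

For the quadratic terms let $h$ be a free wave as in Lemma \ref{L2}b. Then $\|h\|_{W_K}\lesssim\|h\|_{V_K}$ by Lemma \ref{L2}a. From \eqref{1.5} we get
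$$\iint h\cdot(J_2-\tilde J_2)=-\re\big(\cT_\psi(h,u)+\cT_{\tilde\psi}(h,u)\big).$$
By \eqref{2.12}, \eqref{2.13} and \eqref{2.16}, with the same geometric mean as in part c, the absolute value of this expression is
$$\lesssim\sum_N\min\big(K^{\frac15}N_*^{-\frac1{50}},\,TK^{\frac32}\big)D\,\|h\|_{V_K}\lesssim T^{\frac1{100}}K^{\frac15}D\,\|h\|_{V_K}.$$
The same holds on every interval $[0,t]\subset I$. As $\frac15<\frac14$, Lemma \ref{L2}b and the energy inequality for the wave equation give
$$\|a\|_{L^\infty H^{\frac34}}+\|\partial_ta\|_{L^\infty H^{-\frac14}}\lesssim d(0)+T^\delta D .$$

Parts c and d show that $D\le Cd(0)+CT^\delta D$, where $C$ depends only on ${\mathcal E}$, $g$ and $Z$. Choose $T$ with $CT^\delta\le\frac12$. Finitely many steps of this length cover $[0,T_0]$.
\end{proof}

\section{Global well-posedness results}

In this section $0\le g\le1$. The system is invariant under the time reversal
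$$(\psi,A)(t)\mapsto(\sigma_2\bar\psi,-A)(-t),$$
so Theorem \ref{T1} also holds backward in time.

We first need weak solutions that satisfy the energy inequality. For $g=0$ and $g=1$ such a construction is the subject of \cite{GNS} and \cite{K}. We include a short proof in the form required here.

\begin{prop}
\label{P6}
We have $Z_c(g,q)=\infty$ for $g<1$, and $Z_c(1,q)>0$. Let $0\le Z<Z_c(g,q)$. Then all data in $\cH_q$ admit a global solution which is a finite energy solution on each compact interval and satisfies $E_Z(t)\le E_Z(0)$ for all $t\in\R$. Its norm in $\cH$ on $[-T_0,T_0]$ is bounded in terms of $T_0$ and the norm of the data.
\end{prop}

\begin{proof}
All terms of $E_0$ are nonnegative. The identity
$$\|\sigma\cdot\nabla_A\psi\|_{L^2}^2=\|\nabla_A\psi\|_{L^2}^2-\int B\cdot\langle\psi,\sigma\psi\rangle\,dx$$
and the diamagnetic and Sobolev inequalities give, on $\cH_q$,
$$\|\nabla_A\psi\|_{L^2}^2\le E_0+\|B\|_{L^2}\|\psi\|_{L^4}^2\le E_0+C_qE_0^{\frac12}\|\nabla_A\psi\|_{L^2}^{\frac32}.$$
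Hence $\|\nabla_A\psi\|_{L^2}\le C_q(1+E_0)$. Since $\|A\psi\|_{L^2}\lesssim\|\nabla A\|_{L^2}\|\psi\|_{L^3}$, the energy $E_0$ also controls $\|\nabla\psi\|_{L^2}$.

By Hardy's inequality, $\int|\psi|^2|x|^{-1}dx\lesssim q^{1/2}\|\nabla_A\psi\|_{L^2}$. This proves $Z_c>0$. For $g<1$ we have $E_0\ge(1-g)\|\nabla_A\psi\|_{L^2}^2$, so that $Z_c=\infty$. If $Z<Z_c$, choose $Z'>Z$ such that $E_{Z'}$ is bounded below on $\cH_q$. Then
$$E_Z=\tfrac Z{Z'}E_{Z'}+\big(1-\tfrac Z{Z'}\big)E_0,$$
so $E_Z$ controls $E_0$.

Now apply the sharp Fourier cutoff to $|\xi|\le n$ to the data and to the right hand sides of \eqref{1.1} and \eqref{1.2}. This gives an ordinary differential equation with locally Lipschitz right hand side in a closed subspace of $L^2\times L^2\times L^2$. It conserves the charge and $E_Z$. By the preceding bounds, and because $\|A(t)\|_{L^2}$ grows at most linearly, its solutions $(\psi^n,A^n)$ are global and are bounded in $\cH$ on bounded intervals.

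The derivatives $\partial_t\psi^n$ and $\partial_t^2A^n$ are bounded in $H^{-1}$. Along a subsequence, $(\psi^n,A^n,\partial_tA^n)(t)$ therefore converges weakly in $\cH$ for every $t$. In addition $\psi^n(t)$ and $A^n(t)$ converge strongly in $L^p_{loc}$ for $p<6$. It follows that $\nabla_{A^n}\psi^n$ and $\nabla\Phi^n$ converge weakly in $L^2$, and $J^n$ weakly in $L^{3/2}$, to the corresponding expressions for the limit. So the limit solves the system.

Each term of $E_0$ is lower semicontinuous under this convergence, and $\int|\psi|^2|x|^{-1}dx$ is continuous. The initial energies converge to $E_Z(0)$. This gives the energy inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem2label}]
\renewcommand{\qedsymbol}{$\square$}
By Theorem \ref{T1}, the solution of Proposition \ref{P6} is the only finite energy solution with the given data. Conservation of energy follows from uniqueness by a classical argument, cf. \cite{GV}. Apply Proposition \ref{P6} with any initial time $t_1$. The resulting solution is the one we already have, so $E_Z(t_2)\le E_Z(t_1)$ for all $t_1,t_2$. Hence $E_Z$ is constant.

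For the continuity statements we use the following fact. Suppose that a sequence $(\psi^n,A^n,A_1^n)$ converges weakly in $\cH$, that $\psi^n$ and $A^n$ converge strongly in $L^2$, and that the energies converge to the energy of the limit. Then the convergence is strong in $\cH$.

Indeed, the nuclear term converges and all terms of $E_0$ are lower semicontinuous. So each term of $E_0$ converges. In particular $A^n$ converges in $H^1$ and $A_1^n$ in $L^2$. The sum of the first two terms of $E_0$ equals
$$\|\nabla\psi\|_{L^2}^2+\int\big(|A|^2|\psi|^2-2A\cdot\im\langle\psi,\nabla\psi\rangle-gB\cdot\langle\psi,\sigma\psi\rangle\big)dx .$$
This integral converges along the sequence, because $A^n$ converges in $H^1$ and $\psi^n$ in $L^3\cap L^4$. Therefore $\|\nabla\psi^n\|_{L^2}$ converges to the norm of the limit, which proves the fact.

Our solution is weakly continuous in $\cH$, and $\psi$ and $A$ are continuous in $L^2$. Since the energy is constant, the solution belongs to $C^0(\R,\cH)$.

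Finally, let a sequence of data converge in $\cH_q$, and let $t_n\to t$. The corresponding solutions are uniformly bounded in $\cH$ on bounded intervals. By Theorem \ref{T1}, their values at time $t_n$ converge in $L^2\times H^{3/4}\times H^{-1/4}$ to the value of the limiting solution at time $t$. The energies converge because they are conserved. So the convergence holds in $\cH$. This is equivalent to the asserted continuity of the solution map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
By weak continuity and time reversal it is enough to consider $I=[0,1]$. Constants may now also depend on the higher norms of the data.

\noindent{\bf a.} Smoothing of $A$.\\
Let $h$ be a free wave as in Lemma \ref{L2}b. From \eqref{1.5}, \eqref{2.10} and \eqref{2.12} we obtain, on $I$ and on all its subintervals,
$$\Big|\iint h\cdot J_2\Big|\lesssim\sum_NK^{\frac15}\frac N{N_*}N_*^{-\frac1{20}+}N^{-1+}\|h\|_{V_K}\lesssim K^{-\frac45}\|h\|_{V_K}.$$
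By \eqref{2.5}, $A|\psi|^2\in L^1H^{3/4}$. Hence Lemma \ref{L2}b and the energy inequality for the wave equation give
$$A\in L^\infty H^{\frac74},\qquad\partial_tA\in L^\infty H^{\frac34}.$$
In particular $A$ is bounded and $B\in L^\infty L^3$, so that $G\in L^\infty L^2$.

\noindent{\bf b.} The initial increments.\\
Let $0<\ell\le1$. Duhamel's formula and part a show that
$$\|\psi(\ell)-\psi_0\|_{L^2}+\|A(\ell)-A_0\|_{H^{\frac34}}\lesssim\ell .$$
The function $w=\psi-e^{it\Delta}\psi_0$ is bounded in $H^1$, vanishes at $t=0$, and solves $\cL w=G$. Lemma \ref{L1} with $\tau=1/N$ gives
$$\|w_N\|^2_{L^2([0,\ell],L^6)}\lesssim\ell/N .$$
By Bernstein's inequality $\|w\|_{L^2([0,\ell],L^{12})}\lesssim\ell^{1/2}$. Since $H^2\subset L^{12}$, it follows that $\int_0^\ell\|\psi\|_{L^{12}}dt\lesssim\ell$. We have $\|J\|_{H^{-1/4}}\lesssim1+\|\psi\|_{L^{12}}$, so \eqref{1.2} and part a imply
$$\|\partial_tA(\ell)-A_1\|_{H^{-\frac14}}\lesssim\ell .$$

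\noindent{\bf c.} Conclusion.\\
Apply Theorem \ref{T1} to $(\psi,A)$ and its time translate $(\psi,A)(\cdot+\ell)$. By part b,
$$\|\psi(t+\ell)-\psi(t)\|_{L^2}\lesssim\ell\quad\text{for }t\in I.$$
Thus $\partial_t\psi\in L^\infty L^2$, and $\Delta\psi=G-i\partial_t\psi\in L^\infty L^2$. It follows that $J\in L^\infty H^1$. The energy inequality for \eqref{1.2} now gives $(A,\partial_tA)\in L^\infty(H^2\times H^1)$.
\end{proof}

\makeatletter
\@namedef{r@Theorem2label}{{1.2}{}}
\immediate\write\@auxout{\string\newlabel{Theorem2label}{{1.2}{}}}
\makeatother

\end{document}
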